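\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,parskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Diff}{\operatorname{Diff}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{assu}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\title{Point Realizations and Smooth Vectors for Groups of Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Mackey's point realization theorem and G\aa rding's theorem on smooth vectors for a class of Lie groups modelled on nuclear spaces. The class contains the diffeomorphism group and the current groups of any closed manifold $M$. In particular, every continuous unitary representation of $\Diff^{\infty}(M)$ is smooth. For $1\leq r\leq\infty$, the point realization theorem holds for $\Diff^{r}(M)$ if and only if $r=\infty$.
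\end{abstract}

\section{Introduction}

Our purpose is to extend to groups of diffeomorphisms two classical theorems whose proofs rest on Haar measure. Suppose that the elements $g$ of a Polish group $G$ are assigned, in a continuous way, nonsingular transformations $T_g$ of a standard probability space, and that
\begin{equation}\label{nearAction}
T_{gh}(\omega)=T_g(T_h(\omega)),\quad\text{for almost every }\omega.
\end{equation}
Such a family is called a Boolean action. The exceptional set in \eqref{nearAction} depends on $g$ and $h$, and one asks for a point realization, that is, a genuine action on points which induces the given one. Mackey \cite{Mackey} proved that it exists when $G$ is locally compact. A group is said to have the \emph{Mackey property} if all its measure-preserving Boolean actions have point realizations.

There is a parallel question for a continuous unitary representation of a Lie group. Each one-parameter subgroup has a generator with its own domain, and one asks for a dense space of smooth vectors, on which the whole Lie algebra acts. G\aa rding \cite{Garding} proved that it exists in finite dimensions.

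Both theorems can fail for large groups. Glasner, Tsirelson and Weiss \cite{GTW} showed that nontrivial measure-preserving Boolean actions of L\'evy groups have no point realization. Moore and Solecki \cite{MS} showed that the group of continuous maps from $[0,1]$ to the circle $\mathbb{T}$ does not have the Mackey property. The property does hold for closed subgroups of the infinite symmetric group \cite{GW} and, more generally, for Polish groups of isometries of locally compact separable metric spaces \cite{KS}. For diffeomorphism groups, particular measure-preserving actions on points were constructed in \cite{AR}.

Belti\c{t}\u{a} and Neeb \cite{BN} found a continuous unitary representation of a Banach--Lie group without nonzero smooth vectors; see \cite{Neeb:2010} for the general theory. Positive results are known for the canonical commutation relations over nuclear spaces \cite{Hegerfeldt} and for direct limits of finite dimensional groups \cite{Danilenko}. The works closest to ours are those of Shimomura and Zellner. Shimomura \cite{Shimomura} used the quasi-invariant measures of Shavgulidze \cite{Shavgulidze} to obtain smooth vectors for representations which extend continuously to a group of diffeomorphisms of finite smoothness. Zellner \cite{Zellner} obtained them for positive energy representations of the Virasoro group and of extended loop groups. As far as we know, both questions have remained open for general actions and representations of diffeomorphism groups, even for the circle.

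Let $M$ be a closed manifold of positive dimension. We answer the two questions as follows.
\begin{enumerate}
\item For $1\leq r\leq\infty$, the group $\Diff^r(M)$ has the Mackey property if and only if $r=\infty$. For $r=\infty$ every Boolean action, measure-preserving or not, is induced by a continuous action on a compact metrizable space.
\item Every continuous unitary or projective unitary representation of $\Diff^\infty(M)$ is smooth. No extension property and no spectral condition is required.
\end{enumerate}
The positive statements also hold for the groups of volume-preserving and of symplectic diffeomorphisms, for the current groups $C^\infty(M,K)$, and for $C^\infty(M,K)\rtimes\Diff^\infty(M)$ (see Theorems \ref{theoSmoothCase} and \ref{theoFiniteCase}).

Our starting point is the way in which Fonseca-Mora \cite{FM} constructs stochastic integrals in the dual of a nuclear space $\Phi$. The integral is first defined against each test function, up to a null set depending on that function. Continuity in the test function and a Hilbert--Schmidt embedding then yield one version for all test functions, by a regularization theorem of It\^o--Nawata type (see \cite{Ito}). This is a commutative instance of our problem. Indeed, a continuous linear map $X:\Phi\to L^0(\Omega)$ defines the Boolean action $(\omega,z)\mapsto(\omega,e^{iX(\phi)(\omega)}z)$ of the additive group $\Phi$ on $\Omega\times\mathbb{T}$, and a $\Phi'$-valued version of $X$ realizes this action on points.

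We carry this use of nuclearity over to noncommutative groups. As a substitute for Haar measure we take the laws of random products $\exp(Y_1)\cdots\exp(Y_J)$, where the $Y_j$ are independent and lie in finite dimensional spaces of increasing frequency. A left translation can be absorbed, one factor at a time, by shifting each $Y_j$ by a function of the preceding variables. Nuclearity makes the total cost of the shifts finite, with a bound in a single Hilbertian norm. An iteration in the manner of Nash and Moser (see \cite{Hamilton}) shows that the part which is not absorbed tends to the identity in the $C^\infty$ topology. For this reason we never have to extend an action to a completion of the group.

Section \ref{secPrelim} fixes the class of groups and the terminology. The random products are studied in Section \ref{secMeasures}, and the two regularization theorems are deduced in Section \ref{secReg}. Section \ref{secAppl} verifies the hypotheses for the groups listed above and gives the counterexample for finite $r$.

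\section{Preliminaries}\label{secPrelim}

\subsection{Lie Groups Modelled on Nuclear Spaces}

For the calculus on locally convex Lie groups we refer to \cite{Neeb:2006}. A map is smooth if its iterated directional derivatives exist and are jointly continuous.

Let $G$ be a Fr\'echet--Lie group with identity $e$, Lie algebra $\g$ and a smooth exponential map. For a smooth path $\gamma$ in $G$ let $\delta\gamma=\dot\gamma\gamma^{-1}$ be its right logarithmic derivative. For smooth paths $\gamma,\eta$ in $G$ and $Y$ in $\g$ we have the standard formulas
\begin{equation}\label{logDerivative}
\delta(\gamma\eta)=\delta\gamma+\Ad(\gamma)\delta\eta,\qquad
\delta(\exp Y)=\int_0^1\Ad(\exp tY)\dot Y\,dt.
\end{equation}
Let $|\cdot|_0\leq|\cdot|_1\leq\cdots$ be norms defining the topology of $\g$. Put
$$
L_k(\gamma)=\int_0^1|\delta\gamma(\theta)|_k\,d\theta,\qquad
\ell_k(g)=\inf\{L_k(\gamma):\gamma(0)=e,\ \gamma(1)=g\}.
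$$
Then $\ell_k$ is finite on the identity component, $\ell_k(gh)\leq\ell_k(g)+\ell_k(h)$, and $\ell_k(\exp X)\leq|X|_k$. Taking line segments in a chart shows that $\ell_k(g)\to0$ as $g\to e$.

\begin{assu}\label{assuGroup}
In Sections \ref{secMeasures} and \ref{secReg}, $G$ is a second countable group as above, and there is an integer $b\geq1$ for which the following hold.

\textbf{(A1)} There is a self-adjoint operator $\Lambda\geq1$ on a real Hilbert space with norm $|\cdot|_0$ such that $\Lambda^{-b}$ is Hilbert--Schmidt, $\g=\bigcap_k\operatorname{Dom}(\Lambda^k)$ and $|X|_k=|\Lambda^kX|_0$.

\textbf{(A2)} We have $|[Y,X]|_0\leq C|Y|_b|X|_b$ for $X,Y\in\g$, and for every integer $k\geq0$,
$$
|\Ad(\exp Y)X|_k\leq C_k\left(|X|_k+|Y|_{k+b}|X|_0\right),\quad\text{whenever }|Y|_b\leq1.
$$

\textbf{(A3)} Every neighbourhood of $e$ contains a set $\{\ell_k<\varepsilon\}$ with $k\geq 0$ and $\varepsilon>0$.
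\end{assu}

By (A1) the space $\g$ is nuclear, and $k\mapsto|X|_k$ is logarithmically convex. Constants written $C$ or $C_k$ depend only on the data in Assumption \ref{assuGroup} and on $k$, and may change from line to line.

\subsection{Dual Representations and Boolean Actions}

\begin{defi}
Let $E$ be the dual of a Banach space $E_*$. A \emph{dual representation} of a topological group $G$ is a homomorphism $\pi$ into the group of weak$^*$ continuous linear isometries of $E$ onto itself, such that $g\mapsto\pi(g)_*\xi$ is norm continuous for each $\xi\in E_*$. Here $\pi(g)_*$ is the preadjoint of $\pi(g)$. If $G$ is a Lie group, a vector $v\in E$ is \emph{smooth} if $g\mapsto\pi(g)v$ is smooth for the norm topology of $E$.
\end{defi}

Strongly continuous unitary and orthogonal representations are dual representations. For $U\subseteq G$ and $v\in E$ we denote by $\mathcal{C}(U,v)$ the weak$^*$ closed convex hull of $\pi(U)v$. It is weak$^*$ compact.

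\begin{defi}
Let $(\Omega,\mathscr{F},\Prob)$ be a standard probability space. A \emph{Boolean action} of $G$ is a dual representation $\alpha$ on $L^\infty(\Prob)=L^1(\Prob)^*$ by $*$-automorphisms. It is \emph{measure-preserving} if $\Exp\,\alpha_gf=\Exp f$ for all $g$ and $f$.

A \emph{point realization} of $\alpha$ consists of a Borel action of $G$ on a standard Borel space $Z$, a quasi-invariant probability measure $\nu$ on $Z$, and a $*$-isomorphism $\iota:L^\infty(\nu)\to L^\infty(\Prob)$ such that $\Exp\,\iota(f)=\int f\,d\nu$ and $\iota(f\circ g^{-1})=\alpha_g\iota(f)$.
\end{defi}

In the notation of \eqref{nearAction}, $\alpha_gf=f\circ T_g^{-1}$. We call $f\in L^\infty(\Prob)$ \emph{$G$-continuous} if $\|\alpha_gf-f\|_\infty\to0$ as $g\to e$.

\begin{theo}[\cite{GTW}, Theorem 2.2]\label{theoGTW}
A measure-preserving Boolean action of a Polish group $G$ has a point realization if and only if some sequence of $G$-continuous functions generates $\mathscr{F}$ up to null sets.
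\end{theo}

\section{Asymptotically Quasi-Invariant Measures}\label{secMeasures}

Let $\mathrm{UC}(G)$ be the space of bounded scalar functions $F$ on $G$ such that $\sup_{h\in G}|F(uh)-F(h)|\to0$ as $u\to e$. All our positive results follow from the next theorem.

\begin{theo}\label{theoMeasures}
For every neighbourhood $U$ of $e$ there exist an integer $m$, a constant $\kappa>0$ and probability measures $\mu_J$, $J\geq1$, supported on compact subsets of $U$, such that
\begin{equation}\label{mainEstimate}
\limsup_{J\to\infty}\left|\int\bigl(F(gh)-F(h)\bigr)\,\mu_J(dh)\right|\leq\kappa\,\ell_m(g)\sup_{h\in U}|F(h)|
\end{equation}
for all $F\in\mathrm{UC}(G)$ and all $g\in G$ with $\kappa\,\ell_m(g)<1$.
\end{theo}

We first describe the construction and isolate its main estimate. By (A3) there are $k_0$ and $0<\varepsilon\leq1/2$ with $\{\ell_{k_0}<2\varepsilon\}\subseteq U$. Set
$$
s=k_0+2b+1,\qquad\lambda_j=2^{j^2},\qquad a_j=\varepsilon\lambda_j^{-s}.
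$$
For $j\geq1$ let $P_j$ be the spectral projection of $\Lambda$ for $[1,\lambda_j]$, let $V_j\subseteq\g$ be its range, and let $n_j=\dim V_j$. By (A1),
\begin{equation}\label{spectral}
n_j\leq\|\Lambda^{-b}\|_{\mathrm{HS}}^2\lambda_j^{2b},\qquad
|P_jX|_k\leq\lambda_j^k|X|_0,\qquad
|X-P_jX|_0\leq\lambda_j^{-k}|X|_k.
\end{equation}
Call $Y\in V_j$ \emph{$j$-small} if $|Y|_0\leq2a_j$. Such a $Y$ satisfies $|Y|_{k+b}\leq\lambda_j^{k-b-1}$ for all $k\geq0$. Hence (A2) gives, for $|t|\leq1$,
\begin{equation}\label{smallBounds}
|\Ad(\exp tY)X|_k\leq C_k\bigl(|X|_k+\lambda_j^{k-1}|X|_0\bigr),\qquad
|[Y,P_jX]|_0\leq C\lambda_j^{-1}|X|_0.
\end{equation}
In particular $|\Ad(\exp tY)X|_0\leq C|X|_0$. If $Y_j$ is $j$-small for each $j\leq J$, then $\sum_j|Y_j|_{k_0}\leq2\varepsilon\sum_j\lambda_j^{-1}<2\varepsilon$, and so
\begin{equation}\label{productInU}
\exp(Y_1)\cdots\exp(Y_J)\in U.
\end{equation}

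Now let $\gamma:[0,1]\to G$ be a smooth path with $\gamma(0)=e$, and let $Y_j\in V_j$ for $j\geq1$. Starting from $\gamma_0=\gamma$ and $R_0=\delta\gamma$, define recursively
\begin{equation}\label{recursion}
\begin{gathered}
Y_j(\theta)=Y_j+\int_0^\theta P_jR_{j-1}(\tau)\,d\tau,\\
\gamma_j(\theta)=\exp(-Y_j(\theta))\,\gamma_{j-1}(\theta)\exp(Y_j),\qquad R_j=\delta\gamma_j.
\end{gathered}
\end{equation}
These paths are smooth, $\gamma_j(0)=e$, and
\begin{equation}\label{passThrough}
\gamma(\theta)\exp(Y_1)\cdots\exp(Y_J)=\exp(Y_1(\theta))\cdots\exp(Y_J(\theta))\,\gamma_J(\theta).
\end{equation}
We measure the remainder $R_j$ in the norms $\|X\|_{k,j}=|X|_k+\lambda_j^k|X|_0$.

\begin{lemm}\label{lemmRemainder}
For each $k\geq1$ there is a constant $D_k\geq2$, independent of $\gamma$ and of $(Y_i)$, with the following property. If $j\geq0$ and $Y_i(\theta)$ is $i$-small for $1\leq i\leq j$, then
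$$
\|R_j(\theta)\|_{k,j}\leq D_k^{\,j+1}|R_0(\theta)|_k.
$$
\end{lemm}

\begin{proof}
The case $j=0$ holds because $\lambda_0=1$. Let $j\geq1$, omit $\theta$ from $R_j(\theta)$, and put $A_t=\Ad(\exp(-tY_j(\theta)))$. By \eqref{logDerivative} and \eqref{recursion},
\begin{align}
R_j&=A_1R_{j-1}-\int_0^1A_tP_jR_{j-1}\,dt\label{formOne}\\
&=A_1(R_{j-1}-P_jR_{j-1})-\int_0^1\!\!\int_t^1A_\tau[Y_j(\theta),P_jR_{j-1}]\,d\tau\,dt.\label{formTwo}
\end{align}
The projection $P_j$ is a contraction for each norm $|\cdot|_k$. Thus \eqref{formOne} and \eqref{smallBounds} give
$$
|R_j|_k\leq C_k\bigl(|R_{j-1}|_k+\lambda_j^{k-1}|R_{j-1}|_0\bigr),
$$
while \eqref{formTwo}, \eqref{spectral} and \eqref{smallBounds} give
$$
|R_j|_0\leq C\bigl(\lambda_j^{-k}|R_{j-1}|_k+\lambda_j^{-1}|R_{j-1}|_0\bigr).
$$
Multiply the second inequality by $\lambda_j^k$ and add it to the first. Since
\begin{equation}\label{ratio}
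\lambda_j^{k-1}\lambda_{j-1}^{-k}=2^{-j^2+k(2j-1)}\leq2^{k^2},
\end{equation}
we obtain $\|R_j\|_{k,j}\leq D_k\|R_{j-1}\|_{k,j-1}$ with $D_k$ independent of $j$. The lemma follows by induction.
\end{proof}

Note that the lemma holds for every $k$, although the exponent $s$ is fixed.

\begin{proof}[Proof of Theorem \ref{theoMeasures}]
Let $Y_1,Y_2,\dots$ be independent, with $Y_j$ uniformly distributed on the ball $\{Y\in V_j:|Y|_0\leq a_j\}$. Let $\mu_J$ be the law of $h_J=\exp(Y_1)\cdots\exp(Y_J)$. By \eqref{productInU} it is supported on a compact subset of $U$. Put
$$
m=s+2b+1,\qquad
\kappa_j=2(1+n_j)\,a_j^{-1}D_m^{\,j}\lambda_{j-1}^{-m},\qquad
\kappa=\sum_{j\geq1}\kappa_j.
$$
By \eqref{spectral} we have $\kappa_j\leq C\varepsilon^{-1}D_m^{\,j}\lambda_j^{m-1}\lambda_{j-1}^{-m}$, so the equality in \eqref{ratio} shows that $\kappa<\infty$.

Fix $g$ with $\kappa\,\ell_m(g)<1$ and a smooth path $\gamma$ from $e$ to $g$ with $\kappa L_m(\gamma)<1$, and apply \eqref{recursion}. The rest of the argument has three steps.

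\textbf{Step 1.} \emph{Each $Y_j(\theta)$ is $j$-small.}

Suppose that this holds for all indices less than $j$ and all $\theta$. Lemma \ref{lemmRemainder}, applied to $R_{j-1}$ with $k=m$, yields
\begin{equation}\label{shiftBound}
|Y_j(\theta)-Y_j|_0\leq D_m^{\,j}\lambda_{j-1}^{-m}L_m(\gamma)=\frac{a_j\,\kappa_jL_m(\gamma)}{2(1+n_j)}\leq a_j.
\end{equation}
By induction the claim and \eqref{shiftBound} hold for all $j$ and $\theta$.

Write $Y_j'=Y_j(1)$ and $h_J'=\exp(Y_1')\cdots\exp(Y_J')$. By \eqref{productInU}, $h_J'\in U$.

\textbf{Step 2.} \emph{For every $J$,}
\begin{equation}\label{variation}
|\Exp F(h_J')-\Exp F(h_J)|\leq\kappa L_m(\gamma)\sup_U|F|.
\end{equation}

Let $|c|\leq a$. A Euclidean ball of radius $a$ in dimension $n$ meets its translate by $c$ in a set containing a ball of radius $a-|c|$. The difference of the two uniform distributions therefore has total variation norm at most $2(1-(1-|c|/a)^n)\leq2n|c|/a$.

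For $0\leq j\leq J$ consider
$$
h^{(j)}=\exp(Y_1')\cdots\exp(Y_j')\exp(Y_{j+1})\cdots\exp(Y_J)\in U.
$$
By \eqref{recursion} and \eqref{formOne}, the vectors $Y_1',\dots,Y_{j-1}'$ and $Y_j'-Y_j$ are continuous functions of $Y_1,\dots,Y_{j-1}$. Conditionally on $(Y_i)_{i\neq j}$, the elements $h^{(j-1)}$ and $h^{(j)}$ are thus the same function of a uniform variable and of a fixed translate of it. By \eqref{shiftBound},
$$
|\Exp F(h^{(j)})-\Exp F(h^{(j-1)})|\leq\kappa_jL_m(\gamma)\sup_U|F|.
$$
Summing over $j$ gives \eqref{variation}.

\textbf{Step 3.} \emph{$\Exp F(gh_J)-\Exp F(h_J')\to0$ as $J\to\infty$.}

By \eqref{passThrough} we have $gh_J=u_Jh_J'$, where $u_J=h_J'\gamma_J(1)(h_J')^{-1}$. The path $h_J'\gamma_J(\theta)(h_J')^{-1}$ joins $e$ to $u_J$ and has logarithmic derivative $\Ad(h_J')R_J(\theta)$. Fix $k\geq1$. By \eqref{smallBounds}, each $\Ad(\exp Y_j')$ with $j\leq J$ has norm at most $C_k$ for $\|\cdot\|_{k,J}$. Lemma \ref{lemmRemainder} with $2k$ in place of $k$, together with $|X|_k^2\leq|X|_0|X|_{2k}$, gives
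$$
\|R_J(\theta)\|_{k,J}\leq2D_{2k}^{\,J+1}\lambda_J^{-k}|R_0(\theta)|_{2k}.
$$
Consequently
$$
\ell_k(u_J)\leq2\,C_k^{\,J}D_{2k}^{\,J+1}\,2^{-kJ^2}L_{2k}(\gamma).
$$
The right-hand side is deterministic and tends to zero for every $k\geq1$. By (A3), $u_J\to e$ uniformly in $Y_1,Y_2,\dots$. The claim follows because $F\in\mathrm{UC}(G)$.

We obtain \eqref{mainEstimate} by combining Steps 2 and 3 and taking the infimum over $\gamma$.
\end{proof}

\section{The Regularization Theorems}\label{secReg}

\subsection{Existence of Smooth Vectors}

In this subsection $\pi$ is a dual representation of $G$ on $E$, and $\Delta(g)=\pi(g)-I$.

\begin{theo}\label{theoSmooth}
For every $v\in E$ and every neighbourhood $U$ of $e$, the set $\mathcal{C}(U,v)$ contains a smooth vector. In particular, the smooth vectors are weak$^*$ dense in $E$.
\end{theo}

We will gain one order of regularity at a time, in the following scale.

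\begin{defi}
Let $\mathcal{L}^0=E$. For $n\geq1$ let $\mathcal{L}^n$ be the set of $v\in E$ for which there exist an integer $k$, a constant $c$ and a connected neighbourhood $O$ of $e$ such that
\begin{equation}\label{differences}
\|\Delta(g_1)\cdots\Delta(g_i)v\|\leq c\,\ell_k(g_1)\cdots\ell_k(g_i),\quad 1\leq i\leq n,\ \ g_1,\dots,g_i\in O.
\end{equation}
Put $\mathcal{L}^\infty=\bigcap_n\mathcal{L}^n$.
\end{defi}

\begin{lemm}\label{lemmGain}
Let $n\geq0$ and $v\in\mathcal{L}^n$. For every sufficiently small neighbourhood $U$ of $e$, the set $\mathcal{C}(U,v)$ is contained in $\mathcal{L}^n$ and meets $\mathcal{L}^{n+1}$.
\end{lemm}

\begin{proof}
For $n=0$ the inclusion is trivial. For $n\geq1$ let $k$, $c$ and $O$ be as in \eqref{differences}. The map $(h,X)\mapsto\Ad(h^{-1})X$ is continuous at $(e,0)$ and linear in $X$. Hence there are $k'$ and $c'$ such that $|\Ad(h^{-1})X|_k\leq c'|X|_{k'}$ for all $X\in\g$ and $h\in U$, once $U$ is small. It follows that $\ell_k(h^{-1}gh)\leq c'\ell_{k'}(g)$. For small $U$ there is also a connected neighbourhood $O'$ of $e$ with $h^{-1}O'h\subseteq O$ for all $h\in U$. The identity
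$$
\Delta(g_1)\cdots\Delta(g_i)\pi(h)v=\pi(h)\Delta(h^{-1}g_1h)\cdots\Delta(h^{-1}g_ih)v
$$
shows that all the vectors $\pi(h)v$, $h\in U$, satisfy \eqref{differences} with the same data $k'$, $c''$ and $O'$. These inequalities define a weak$^*$ closed convex set, so they hold on $\mathcal{C}(U,v)$.

Now let $m$, $\kappa$ and $\mu_J$ be given by Theorem \ref{theoMeasures} for $U$. Choose a free ultrafilter $\mathscr{U}$ on the positive integers and define $w\in E$ by
$$
\langle w,\xi\rangle=\lim_{J\to\mathscr{U}}\int\langle\pi(h)v,\xi\rangle\,\mu_J(dh),\quad\xi\in E_*.
$$
By the Hahn--Banach theorem, $w\in\mathcal{C}(U,v)$. Let $D=\Delta(g_1)\cdots\Delta(g_n)$ with $g_i\in O'$, where $D=I$ if $n=0$. For $\xi\in E_*$ the function $F(h)=\langle\pi(h)v,D_*\xi\rangle$ belongs to $\mathrm{UC}(G)$, because
$$
|F(uh)-F(h)|\leq\|v\|\,\|\pi(u)_*D_*\xi-D_*\xi\|.
$$
The integrals in \eqref{mainEstimate} converge along $\mathscr{U}$ to $\langle D\Delta(g)w,\xi\rangle$. Taking the supremum over $\|\xi\|\leq1$ we get
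$$
\|D\Delta(g)w\|\leq\kappa\,\ell_m(g)\sup_{h\in U}\|D\pi(h)v\|,\quad\text{if }\kappa\,\ell_m(g)<1.
$$
The supremum is at most $c''\ell_{k'}(g_1)\cdots\ell_{k'}(g_n)$ if $n\geq1$, and equals $\|v\|$ if $n=0$. Hence $w\in\mathcal{L}^{n+1}$.
\end{proof}

The next lemma is a variant of the criteria for differentiable vectors in \cite{Neeb:2010}.

\begin{lemm}\label{lemmSmooth}
Every $w\in\mathcal{L}^\infty$ is smooth.
\end{lemm}

\begin{proof}
Every vector in $\mathcal{L}^1$ has a norm continuous orbit. Fix $X\in\g$, and put $w(t)=\pi(\exp tX)w$ and $q_t=(w(t)-w)/t$. The vector
$$
\frac1\tau\int_0^\tau\pi(\exp uX)q_t\,du=\frac{1}{\tau t}\left(\int_0^{\tau+t}-\int_0^\tau-\int_0^t\right)w(u)\,du
$$
is symmetric in $\tau$ and $t$. By \eqref{differences} with $i=2$, for small $\tau,t\neq0$ it lies within $c|\tau||X|_k^2$ of $q_t$. Thus $\|q_t-q_\tau\|\leq c(|t|+|\tau|)|X|_k^2$, and $\pi'(X)w=\lim_{t\to0}q_t$ exists in norm.

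In \eqref{differences} take the last group element to be $\exp tX$, divide by $|t|$ and let $t\to0$. This shows that $\pi'(X)w\in\mathcal{L}^\infty$. Repeating the operation, we find for each $n$ constants $c$ and $k$ such that
\begin{equation}\label{multilinear}
\|\pi'(X_1)\cdots\pi'(X_n)w\|\leq c|X_1|_k\cdots|X_n|_k.
\end{equation}

Let $\eta$ be a smooth curve in $G$ with $\eta(0)=e$ and $\dot\eta(0)=X$. The logarithmic derivative of $\exp(-tX)\eta(t)$ vanishes at $t=0$, so $\ell_k(\exp(-tX)\eta(t))=o(t)$ for every $k$. By \eqref{differences} with $i=1$, the map $t\mapsto\pi(\eta(t))w$ has derivative $\pi'(X)w$ at zero. The choice $\eta(t)=\exp(tX_1)\exp(tX_2)$ shows that $\pi'(X)w$ is additive in $X$, and it is clearly homogeneous. All of this applies to every vector of $\mathcal{L}^\infty$.

Define $\Phi_n:G\times\g^n\to E$ for $n\geq0$ by
$$
\Phi_n(g,X_1,\dots,X_n)=\pi(g)\pi'(X_1)\cdots\pi'(X_n)w.
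$$
These maps are continuous, by \eqref{multilinear}, the continuity of the orbits and the fact that $\pi(g)$ is isometric. The derivative of $\Phi_n$ in the direction $(gX_0,Z_1,\dots,Z_n)$ exists and equals
$$
\Phi_{n+1}(g,X_0,X_1,\dots,X_n)+\sum_{i=1}^n\Phi_n(g,X_1,\dots,Z_i,\dots,X_n).
$$
Hence, if all the $\Phi_n$ are of class $C^l$, then all are of class $C^{l+1}$. In particular $\Phi_0$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoSmooth}]
Put $v_0=v$ and $U_0=U$. Suppose that a vector $v_n$ and a neighbourhood $U_n$ of $e$ satisfy $\mathcal{C}(U_n,v_n)\subseteq\mathcal{L}^n$. By Lemma \ref{lemmGain} we can choose a neighbourhood $V$ of $e$ with $VV\subseteq U_n$, a vector $v_{n+1}\in\mathcal{C}(V,v_n)\cap\mathcal{L}^{n+1}$, and then a neighbourhood $U_{n+1}\subseteq V$ with $\mathcal{C}(U_{n+1},v_{n+1})\subseteq\mathcal{L}^{n+1}$. Since each $\pi(h)$ is weak$^*$ continuous,
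$$
\mathcal{C}(U_{n+1},v_{n+1})\subseteq\mathcal{C}(VV,v_n)\subseteq\mathcal{C}(U_n,v_n).
$$
These nonempty weak$^*$ compact sets have a common point. It lies in $\mathcal{C}(U,v)\cap\mathcal{L}^\infty$ and is smooth by Lemma \ref{lemmSmooth}. Finally, every weak$^*$ closed convex neighbourhood of $v$ contains $\mathcal{C}(U,v)$ for small $U$, which proves density.
\end{proof}

\begin{coro}\label{coroReps}\hfill
\begin{enumerate}
\item Every strongly continuous unitary or orthogonal representation of $G$ has a norm dense space of smooth vectors.
\item For every continuous projective unitary representation of $G$, the rays with smooth orbit map are dense in the projective space.
\item If $G$ acts by automorphisms on a von Neumann algebra, with norm continuous orbits in the predual, then the smooth elements are $\sigma$-weakly dense.
\end{enumerate}
\end{coro}

\begin{proof}
Part 1 holds because a weakly dense subspace of a Hilbert space is norm dense. Part 3 is a special case of Theorem \ref{theoSmooth}.

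For part 2, identify rays with orthogonal projections of rank one. Conjugation defines a strongly continuous orthogonal representation of $G$ on the self-adjoint Hilbert--Schmidt operators. If such an operator $A$ is at distance less than $1/4$ from a projection of rank one, then
$$
Q(A)=\frac1{2\pi i}\oint_{|z-1|=1/2}z^{-1}A(z-A)^{-1}\,dz
$$
is its spectral projection for the unique eigenvalue near $1$, and has rank one. The map $Q$ is analytic for the Hilbert--Schmidt norm, commutes with unitary conjugation and fixes the projections of rank one. By part 1, any such projection $P$ is a limit of smooth vectors $A_n$. The $Q(A_n)$ are then smooth rays converging to $P$.
\end{proof}

The conclusion of part 2 is the smoothness hypothesis under which Janssens and Neeb \cite{JN} relate projective representations to central Lie group extensions.

\begin{rema}
The Hilbert--Schmidt condition cannot be removed. The additive group $L^2([0,1];\R)$, with $\Lambda=I$, satisfies the rest of Assumption \ref{assuGroup}. Its representation on $L^2([0,1];\mathbb{C})$ by multiplication with $e^{iX}$ has no nonzero smooth vector \cite{BN}.
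\end{rema}

\subsection{Existence of Point Realizations}

\begin{theo}\label{theoPoint}
Every Boolean action of $G$ has a point realization in which $Z$ is compact and metrizable and the action $G\times Z\to Z$ is continuous.
\end{theo}

\begin{proof}
The $G$-continuous functions form an invariant unital $C^*$-subalgebra of $L^\infty(\Prob)$. By Theorem \ref{theoSmooth} it is weak$^*$ dense, and hence it is dense in $L^2(\Prob)$. From here we follow the construction in \cite{GTW}, allowing the measure to be only quasi-invariant.

Choose a countable set of $G$-continuous functions that is dense in $L^2(\Prob)$, and let $\mathcal{A}$ be the unital $C^*$-algebra generated by their orbits. It is invariant, and it is separable because $G$ is separable and the orbits are norm continuous. Its spectrum $Z$ is thus compact and metrizable. Let $\iota:C(Z)\to\mathcal{A}$ be the inverse Gelfand transform. Norm continuity of the orbits gives a continuous action of $G$ on $Z$ with $\iota(f\circ g^{-1})=\alpha_g\iota(f)$. Define $\nu$ by $\int f\,d\nu=\Exp\,\iota(f)$.

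The map $\iota$ extends to a unitary operator from $L^2(\nu)$ onto $L^2(\Prob)$, which conjugates the algebra of multiplications $C(Z)''=L^\infty(\nu)$ to $\mathcal{A}''\subseteq L^\infty(\Prob)$. The first algebra is maximal abelian, so the inclusion is an equality. Hence $\iota$ extends to a $*$-isomorphism of $L^\infty(\nu)$ onto $L^\infty(\Prob)$ which preserves integrals.

For $g\in G$, the functional $f\mapsto\Exp\,\alpha_g\iota(f)$ is a faithful normal state on $L^\infty(\nu)$, and on $C(Z)$ it equals $\int f\circ g^{-1}\,d\nu$. Therefore $\nu$ is quasi-invariant. The normal automorphisms $f\mapsto f\circ g^{-1}$ and $\iota^{-1}\alpha_g\iota$ agree on $C(Z)$, and so they agree on $L^\infty(\nu)$.
\end{proof}

\section{Applications to Groups of Diffeomorphisms}\label{secAppl}

In this section $M$ is a compact smooth manifold without boundary, of dimension $d\geq1$. The group $\Diff^r(M)$ carries the $C^r$ topology.

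\subsection{Smooth Diffeomorphisms and Current Groups}

\begin{theo}\label{theoSmoothCase}
Let $K$ be a second countable finite dimensional Lie group. Let $G$ be $\Diff^\infty(M)$, $C^\infty(M,K)$, $C^\infty(M,K)\rtimes\Diff^\infty(M)$, or the subgroup of $\Diff^\infty(M)$ preserving a volume form or a symplectic form. Then $G$ satisfies Assumption \ref{assuGroup}. Consequently every Boolean action of $G$ has a point realization, and all the conclusions of Corollary \ref{coroReps} hold for $G$.
\end{theo}

\begin{proof}
With the $C^\infty$ topology, these are second countable Fr\'echet--Lie groups with smooth exponential maps (see \cite{Hamilton,KM}). Fix a Riemannian metric and an integer $b>d/2+1$.

\textbf{Step 1.} \emph{Conditions (A1) and (A3).}

In the first three cases $\g$ is the space of smooth sections of a vector bundle $\mathcal{E}$. Give $\mathcal{E}$ a Euclidean structure and a metric connection $\nabla$, and put $\Lambda=(1+\nabla^*\nabla)^{1/2}$. For a volume form, choose the metric so that it induces this form. The metric then identifies $\g$ with the coclosed $1$-forms. For a symplectic form, contraction with the form identifies $\g$ with the closed $1$-forms. In these two cases let $\Lambda$ be the restriction of $(1+dd^*+d^*d)^{1/2}$ to the $L^2$ closure of this space of forms, which is a reducing subspace.

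In all cases, elliptic regularity shows that $|\cdot|_k$ is equivalent on $\g$ to the Sobolev norm $\|Z\|_{H^k}=(\sum_{i\leq k}\|\nabla^iZ\|_{L^2}^2)^{1/2}$. Weyl's law then gives (A1).

A path $\gamma$ starting at $e$ is recovered from $\delta\gamma$ by solving an ordinary differential equation in $M$, in $K$ or in $M\times K$, with a point of $M$ as initial value or parameter. Gronwall's inequality for the differentiated equations shows that $\gamma(1)$ is $C^l$-close to $e$ when $\int_0^1\|\delta\gamma\|_{C^{l+1}}\,d\theta$ is small. With the Sobolev embedding this gives (A3).

\textbf{Step 2.} \emph{Condition (A2).}

In each case the bracket has the form
$$
[Y,Z]=\nabla_{a(Y)}Z+B(Y,Z)+B'(\nabla Y,Z),
$$
where $a$ is a bundle map into $TM$ and $B,B'$ are bilinear bundle maps. Since $\|Y\|_{C^{l+1}}\leq C_l|Y|_{l+b}$, the first inequality of (A2) follows.

Let $|Y|_b\leq1$ and $Z_t=\Ad(\exp tY)X$, so that $\dot Z_t=[Y,Z_t]$. By the Leibniz rule,
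$$
\bigl\|\nabla^i[Y,Z]-\nabla_{a(Y)}\nabla^iZ\bigr\|_{L^2}\leq C_i\sum_{l=0}^i\|Y\|_{C^{i-l+1}}\|Z\|_{H^l}.
$$
Integration by parts gives $\langle\nabla_{a(Y)}\nabla^iZ,\nabla^iZ\rangle_{L^2}=-\frac12\int_M\operatorname{div}a(Y)\,|\nabla^iZ|^2$. Hence
$$
\frac{d}{dt}\|Z_t\|_{H^k}^2\leq C_k\|Z_t\|_{H^k}\sum_{l=0}^k|Y|_{b+k-l}|Z_t|_l.
$$
For $k=0$ we get $|Z_t|_0\leq C|X|_0$ on $[0,1]$. For $k\geq1$, logarithmic convexity yields
$$
|Y|_{b+k-l}|Z_t|_l\leq\bigl(|Y|_b|Z_t|_k\bigr)^{l/k}\bigl(|Y|_{b+k}|Z_t|_0\bigr)^{1-l/k}\leq|Z_t|_k+C|Y|_{b+k}|X|_0.
$$
The second inequality of (A2) now follows from Gronwall's inequality.
\end{proof}

\subsection{Diffeomorphisms of Finite Smoothness}

\begin{theo}\label{theoFiniteCase}
For every integer $r\geq1$, the group $\Diff^r(M)$ has a measure-preserving Boolean action without a point realization.
\end{theo}

As in \cite{GTW,MS}, the example is a Gaussian action in which elements arbitrarily close to the identity make any two sets of positive measure overlap. Such actions are called whirly.

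Let $W$ be an isonormal Gaussian process on a separable real Hilbert space $\mathcal{K}$, defined on a standard probability space whose $\sigma$-algebra it generates. For a contraction $S$ on $\mathcal{K}$ let $\Gamma(S)$ be its second quantization on $L^2(\Prob)$, which acts as $S^{\otimes n}$ on the $n$-th Wiener chaos. The map $\Gamma$ preserves products and adjoints, and it is continuous for the weak and for the strong operator topologies. Each $\Gamma(S)$ preserves positivity and expectations (see \cite{Janson}, Chapter 4).

\begin{lemm}\label{lemmPositive}
If $\|S\psi\|<\|\psi\|$ for all $\psi\neq0$, then $\langle\Gamma(S)1_A,1_{A'}\rangle>0$ for all events $A,A'$ of positive probability.
\end{lemm}

\begin{proof}
Put $B=((I+S^*S)/2)^{1/2}$. Then $2^{-1/2}\leq B\leq1$, the operator $S_0=SB^{-1}$ is a contraction, and $1$ is not an eigenvalue of $B$. Thus $B^t\to0$ strongly as $t\to\infty$. It follows that $(\Gamma(B^t))_{t\geq0}$ is a strongly continuous semigroup of self-adjoint, positivity preserving contractions whose fixed vectors are exactly the constants. At each time $t>0$ such a semigroup maps nonzero nonnegative functions to almost surely positive ones (\cite{RS}, Theorem XIII.44). Since $\Gamma(S_0^*)1_{A'}$ is nonnegative and has expectation $\Prob(A')>0$,
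\[
\langle\Gamma(S)1_A,1_{A'}\rangle=\langle\Gamma(B)1_A,\Gamma(S_0^*)1_{A'}\rangle>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoFiniteCase}]
Write $G=\Diff^r(M)$.

\textbf{Step 1.} \emph{Construction of the action.}

Let $N$ be the manifold of $r$-jets at $0$ of curves $c$ in $M$. A chart of $M$ gives coordinates $(x,v_1,\dots,v_r)=(c(0),c'(0),\dots,c^{(r)}(0))$ on $N$. Each $g\in G$ induces a homeomorphism $\hat g$ of $N$. In coordinates it sends $x$ to $g(x)$, and $v_i$ to $Dg(x)v_i$ plus a continuous function of $x,v_1,\dots,v_{i-1}$. By Fubini's theorem, $\hat g$ transforms Lebesgue measure with Jacobian $|\det Dg(x)|^{r+1}$.

Let $\mathcal{K}$ be the real Hilbert space of square integrable half-densities on $N$. The formula
$$
\rho(g^{-1})\psi=|\det Dg|^{(r+1)/2}\,\psi\circ\hat g,
$$
written in coordinates, defines an orthogonal representation of $G$. If $g_n\to g$ and $\psi$ is continuous with compact support, then $\rho(g_n^{-1})\psi\to\rho(g^{-1})\psi$ pointwise. As the norms are equal, the convergence holds in $\mathcal{K}$. Hence $\rho$ is strongly continuous, and the substitution $W(\psi)\mapsto W(\rho(g)\psi)$ defines a measure-preserving Boolean action $\alpha$. On bounded functions, $\alpha_g=\Gamma(\rho(g))$.

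\textbf{Step 2.} \emph{Let $Q=[0,1]^d$ be a cube in a chart, let $\mathcal{K}_Q$ be the subspace of half-densities supported over $Q$, and let $V$ be a symmetric neighbourhood of $e$. Then the weak operator closure of $\rho(V)$ contains an operator $S_Q$ which is the identity on $\mathcal{K}_Q^\perp$, preserves $\mathcal{K}_Q$, and satisfies $\|S_Q\psi\|<\|\psi\|$ for $0\neq\psi\in\mathcal{K}_Q$.}

Choose a nonzero smooth $\mathbb{Z}^d$-periodic function $\phi$ that vanishes near $\partial Q$. Let $e_1$ be the first coordinate vector, and put
$$
g_n(x)=x+\tau n^{-r}\phi(nx)e_1,\quad x\in Q,
$$
with $g_n$ equal to the identity outside $Q$. The $C^r$ norm of $g_n-\mathrm{id}$ is $O(\tau)$, uniformly in $n$. Fix $\tau>0$ so small that every $g_n$ is a diffeomorphism in $V$ and $\tau|\partial_1\phi|<1$. Then $\rho(g_n^{-1})$ preserves $\mathcal{K}_Q$ and is the identity on $\mathcal{K}_Q^\perp$.

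For $y\in\R^d$ let $\Theta_y$ be the transformation of $v=(v_1,\dots,v_r)$ that replaces $v_r$ by
$$
v_r+\tau D^r\phi(y)[v_1,\dots,v_1]\,e_1
$$
and fixes the other components. Its Jacobian is $j(y)=1+\tau\partial_1\phi(y)$ if $r=1$, and $j(y)=1$ if $r\geq2$. Thus $O_y\psi(x,v)=j(y)^{1/2}\psi(x,\Theta_yv)$ is a strongly continuous family of orthogonal operators on $\mathcal{K}_Q$.

The derivatives of $g_n-\mathrm{id}$ of order less than $r$ tend to zero uniformly. Therefore, uniformly on compact sets,
$$
\hat g_n(x,v)=(x,\Theta_{nx}v)+o(1),\qquad|\det Dg_n(x)|^{(r+1)/2}=j(nx)+o(1).
$$
Test with continuous half-densities of compact support and average over the periodic variable $nx$. This shows that on $\mathcal{K}_Q$ the operators $\rho(g_n^{-1})$ converge weakly to
$$
S_Q=\int_Qj(y)^{1/2}O_y\,dy.
$$

If $r=1$, then $j$ is nonconstant and has mean one, so the norm of $S_Q$ on $\mathcal{K}_Q$ is at most $\int_Qj^{1/2}<1$. Let $r\geq2$, and suppose that $\psi\in\mathcal{K}_Q$ and $\|S_Q\psi\|=\|\psi\|$. By strict convexity of the norm, $O_y\psi$ does not depend on $y$. Since $O_y=I$ near $\partial Q$, we have $O_y\psi=\psi$ for all $y$. As $\phi$ is not a polynomial, there is $y$ with $D^r\phi(y)\neq0$, and then $D^r\phi(y)[v_1,\dots,v_1]\neq0$ for almost every $v_1$. For almost every $(x,v_1,\dots,v_{r-1})$, the function $v_r\mapsto\psi(x,v)$ is thus square integrable and invariant under a nonzero translation. Hence $\psi=0$.

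\textbf{Step 3.} \emph{Every $G$-continuous function is constant.}

Let $U$ be a neighbourhood of $e$. Cover $M$ by coordinate cubes $Q_1,\dots,Q_p$, and apply Step 2 with a symmetric $V$ such that $V^p\subseteq U$. Multiplication is separately continuous in the weak operator topology, so $S=S_{Q_p}\cdots S_{Q_1}$ lies in the weak closure of $\rho(U)$.

Suppose that $\|S\psi\|=\|\psi\|$. Then $\|S_{Q_1}\psi\|=\|\psi\|$, so $\psi$ vanishes over $Q_1$ and $S_{Q_1}\psi=\psi$. Continuing with $Q_2,\dots,Q_p$ we find $\psi=0$. Thus Lemma \ref{lemmPositive} applies to $S$. By weak continuity of $\Gamma$, for any events $A,A'$ of positive probability there is $g\in U$ with $\Exp[\alpha_g(1_A)1_{A'}]>0$.

Let $f\in L^\infty(\Prob)$ be real and nonconstant. Choose $t<t'$ such that $A=\{f<t\}$ and $A'=\{f>t'\}$ have positive probability. Then every neighbourhood of $e$ contains a $g$ with $\|\alpha_gf-f\|_\infty\geq t'-t$, so $f$ is not $G$-continuous. The complex case follows by taking real and imaginary parts. By Theorem \ref{theoGTW}, $\alpha$ has no point realization.
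\end{proof}

\end{document}
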